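\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hess}{\operatorname{Hess}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{df}{\sc Definition}[section]
\newtheorem{lem}[df]{\sc Lemma}
\newtheorem{prp}[df]{\sc Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{\sc Arithmetic length spectra in Hadamard manifolds and their products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Hadamard manifold of pinched negative curvature and $\Gamma$ a non-elementary discrete group of isometries. To pass from Patterson-Sullivan measures to mixing and precise orbit counting, one needs the translation lengths of $\Gamma$ to generate a dense subgroup of $\RR$. It has been conjectured that they always do. We disprove this in every dimension $n\ge3$: each finite trivalent metric graph with long enough edges has the marked length spectrum of a convex cocompact $n$-manifold with curvature in $[-1-\eps,-1+\eps]$. We obtain geodesic flows which do not mix, and groups acting on products whose translation vectors span a lattice.

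We also prove the conjecture for manifolds with this pinching and $|\nabla R|\le e^{c/\eps}$, when $\eps$ is small. The counterexamples satisfy $|\nabla R|\le e^{C/\eps}$, so this bound is sharp up to the constant in the exponent.
\end{abstract}

\section{Introduction}

Let $X$ be a Hadamard manifold whose sectional curvature $K$ lies between two negative constants, and let $\Gamma$ be a non-elementary discrete group of isometries of $X$. The method of S.~J.~Patterson (\cite{Pa}) and D.~Sullivan (\cite{Su}) equips the limit set $L_\Gamma\subset\partial X$ with a conformal density whose dimension is the critical exponent $\delta(\Gamma)$. G.~Link (\cite{L14}) extended this method to products $X_1\times\cdots\times X_r$ of rank one Hadamard spaces. There one counts orbit points according to their distance vector
\[
H(o,\gamma o)=\big(d_1(o_1,\gamma o_1),\dots,d_r(o_r,\gamma o_r)\big).
\]
The exponential growth rate in the direction of a unit vector $\theta$ is the exponent of growth $\delta_\theta(\Gamma)$, and Link constructs a density for each regular slope $\theta$ with $\delta_\theta(\Gamma)>0$.

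These results describe the orbit on the exponential scale. For finer information one builds a flow-invariant measure from the density and proves that it is mixing. This step needs a hypothesis on the translation lengths $l(\gamma)=\inf_x d(x,\gamma x)$.

\begin{df}
The length spectrum of $\Gamma$ is {\em arithmetic} if the numbers $l(\gamma)$, $\gamma\in\Gamma$, lie in a discrete subgroup of $\RR$.
\end{df}

F.~Dal'bo (\cite{Da00}) showed that the geodesic flow of $\Gamma\backslash X$ is topologically mixing on its non-wandering set exactly when the length spectrum is non-arithmetic. If the spectrum is non-arithmetic and the Bowen-Margulis measure is finite, then this measure is mixing (M.~Babillot, \cite{Ba}), and the number of orbit points in a ball of radius $t$ is asymptotic to a multiple of $e^{\delta(\Gamma)t}$ (T.~Roblin, \cite{Ro}). R.~Ricks (\cite{Ri}) and Link (\cite{L20}) proved such theorems for rank one Hadamard spaces, again assuming non-arithmeticity.

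The hypothesis fails for trees with integer edge lengths. For manifolds it has been conjectured to hold automatically; see \cite[Section 8.1]{PPS}. It is known to hold
\begin{itemize}
\item if $X$ is a surface (\cite{Da99}) or a symmetric space (\cite{Ki}),
\item if $\Gamma$ contains a parabolic element (\cite{DP}),
\item if $L_\Gamma$ is not totally disconnected (\cite{Bo}, \cite{Da00}).
\end{itemize}
For Zariski dense subgroups of semisimple Lie groups, Y.~Benoist (\cite{Be}) proved that the translation vectors generate a dense subgroup; this is an input to the higher rank ergodic theory of \cite{BLLO}. To our knowledge the conjecture has remained open for Schottky groups in variable curvature and dimension at least three.

Our first result shows that in this case a manifold can have precisely the spectrum of a tree. We write $R$ for the curvature tensor.

\begin{mainthm}\label{A}
For every $n\ge3$ there is $C>0$ such that for every $\eps\in(0,\frac12)$ there is $L_0$ with the following property. Let $\GG$ be a finite connected trivalent metric graph whose edges have length at least $L_0$, and let $\TT$ be its universal cover. Then $\Gamma=\pi_1(\GG)$ acts freely, properly and convex cocompactly on an $n$-dimensional Hadamard manifold $X$ with
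\[
|K+1|\le\eps,\qquad |\nabla R|\le e^{C/\eps},
\]
and every $\gamma\in\Gamma$ has the same translation length in $X$ as in $\TT$. For suitable $o\in X$ and a vertex $v\in\TT$ we have
\[
|d(o,\gamma o)-d_\TT(v,\gamma v)|\le2\qquad\text{for all }\gamma\in\Gamma .
\]
The metric of $\Gamma\backslash X$ is smooth, is conformal to a complete hyperbolic metric, and agrees with that metric outside a compact set.
\end{mainthm}

Giving all edges the same length disproves the conjecture.

\begin{mainthm}\label{B}
For all $n\ge3$, $k\ge2$ and $\eps\in(0,\frac12)$ there is a convex cocompact $n$-manifold $\Gamma\backslash X$ with $|K+1|\le\eps$ such that $\Gamma$ is free of rank $k$ and has arithmetic length spectrum. Its geodesic flow is not topologically mixing on the non-wandering set, its Bowen-Margulis measure is not mixing, and
\[
e^{-\delta(\Gamma)t}\,\#\{\gamma\in\Gamma: d(o,\gamma o)\le t\}
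\]
has no limit as $t\to\infty$.
\end{mainthm}

Among convex cocompact manifolds, no other dimensions or fundamental groups are possible. Surfaces are excluded by \cite{Da99}, and a torsion-free convex cocompact group with totally disconnected limit set is free.

We next return to products. The translation vector of $\gamma$ is the vector of its translation lengths in the $r$ factors.

\begin{mainthm}\label{C}
For all $r\ge2$ and $\eps\in(0,\frac12)$ there is a free group $\Gamma$ acting convex cocompactly on each of $r$ Hadamard $3$-manifolds with $|K+1|\le\eps$, whose translation vectors generate a lattice in $\RR^r$. For a suitable base point $o$ and every unit vector $\theta\in\RR^r_{>0}$, there are arbitrarily large $t$ such that no vector $H(o,\gamma o)$ lies within distance $1$ of $t\theta$.
\end{mainthm}

Thus Benoist's theorem has no analogue in variable curvature. Moreover, in the setting of \cite{L14} the exponent $\delta_\theta(\Gamma)$ cannot in general be refined to an asymptotic formula for the number of distance vectors near $t\theta$, even when the factors are manifolds.

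The last theorem shows that the large derivative of the curvature in Theorem~\ref{A} is unavoidable.

\begin{mainthm}\label{D}
For every $n\ge2$ there is $c>0$ with the following property. If $0<\eps\le c^2$ and $X$ is an $n$-dimensional Hadamard manifold with
\[
|K+1|\le\eps,\qquad|\nabla R|\le e^{c/\eps},
\]
then every non-elementary discrete group of isometries of $X$ has non-arithmetic length spectrum.
\end{mainthm}

In particular, once a bound on $|\nabla R|$ is fixed, the conjecture holds for all sufficiently pinched manifolds. We do not know whether it holds for all real analytic metrics.

To prove Theorem~\ref{A} we arrange that all closed geodesics are, piece by piece, gradient lines of finitely many functions with unit gradient. Their lengths can then be read off from the values of these functions. We thicken $\GG$ to a hyperbolic manifold in which each vertex becomes an ideal triangle. Along each edge there is an explicit solution of $|\nabla u|=1$ with saddle-shaped level surfaces. The two saddles which meet on a side of a triangle differ by a right angle. However, a slowly rotating saddle with principal curvatures $\pm1$ almost solves the Riccati equation of hyperbolic space. So we can turn one saddle into the other over a length of order $1/\eps$ and absorb the error in a conformal factor.

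Changing the curvature in a thin tube around one geodesic is familiar from Franks-type lemmas for geodesic flows (\cite{Co}). The proof of Theorem~\ref{D} uses the classical relation between the cross ratio and the symplectic form (\cite{Ot}, \cite{Liv}). It evaluates this relation along orbits accumulating on a periodic orbit, in the spirit of \cite{FMT}.

Section~\ref{prelim} collects the facts we need about Busemann functions and conformal changes. Section~\ref{triangles} modifies the hyperbolic metric near one ideal triangle, and Section~\ref{gluing} assembles the pieces to prove Theorem~\ref{A}. Theorems~\ref{B} and~\ref{C} are derived in Section~\ref{properties}. Section~\ref{criterion}, which is independent of the construction, proves Theorem~\ref{D}.

\section{Preliminaries}\label{prelim}

Unless we say otherwise, the letter $C$ and all implied constants depend only on the dimension.

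Suppose that $-\kappa_+^2\le K\le-\kappa_-^2<0$. For $\xi\in\partial X$ let $\beta_\xi$ be a Busemann function centered at $\xi$, decreasing towards $\xi$. It is of class $C^2$ and has unit gradient. For a unit vector $v\in T_pX$ let $\Hs(v)$ be the Hessian at $p$ of the Busemann function whose gradient at $p$ is $v$. Then $\Hs(v)v=0$, and the eigenvalues of $\Hs(v)$ on $v^\perp$ lie in $[\kappa_-,\kappa_+]$. Along a geodesic $\sigma$, the restrictions $U(t)$ of $\Hs(\sigma'(t))$ and $S(t)$ of $\Hs(-\sigma'(t))$ to $\sigma'(t)^\perp$ satisfy, in a parallel frame,
\begin{equation}\label{riccati}
U'=-U^2-R_\sigma,\qquad S'=S^2+R_\sigma,\qquad\text{where } R_\sigma=R(\cdot,\sigma')\sigma' .
\end{equation}
For these facts see \cite{HI}.

For distinct $\xi,\eta\in\partial X$ put $m(\xi,\eta)=\min_X(\beta_\xi+\beta_\eta)$. The minimum is attained along the geodesic joining $\xi$ and $\eta$. The {\em cross ratio}
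\[
[\xi,\xi';\eta,\eta']=m(\xi,\eta)+m(\xi',\eta')-m(\xi,\eta')-m(\xi',\eta)
\]
is continuous and does not depend on the normalization of the Busemann functions. If $\gamma_1,\gamma_2$ are hyperbolic isometries without common fixed point, then
\[
\lim_{k\to\infty}\big(l(\gamma_1^k)+l(\gamma_2^k)-l(\gamma_1^k\gamma_2^k)\big)=[\gamma_1^-,\gamma_2^-;\gamma_1^+,\gamma_2^+].
\]
The pairs $(\gamma^-,\gamma^+)$ of fixed points of hyperbolic elements of $\Gamma$ are dense in $L_\Gamma\times L_\Gamma$. This gives the following well-known statement.

\begin{lem}[\cite{Ot}, \cite{Da99}]\label{cross}
If $\Gamma$ is non-elementary and its translation lengths lie in a discrete subgroup of $\RR$, then so do the cross ratios of any four distinct limit points.
\end{lem}

We also use two elementary facts about a conformal change $g=\varphi g_0$.

\begin{lem}\label{conformal}
{\rm(a)} If $g_0$ is hyperbolic and $\|\varphi-1\|_{C^2}\le\frac12$, then $g$ satisfies $|K+1|\le C\|\varphi-1\|_{C^2}$ and $|\nabla R|\le C\|\varphi-1\|_{C^3}$.

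{\rm(b)} If $\varphi=|df|_{g_0}^2$ on an open set, then the integral curves of the $g$-gradient of $f$ in this set are unit speed $g$-geodesics, along which $f$ increases at unit rate.
\end{lem}

\begin{proof}
Part (a) follows from the formula for the curvature tensor of a conformal metric. In (b) we have $|df|_g=1$, so $\nabla_{\nabla f}\nabla f=\frac12\nabla|\nabla f|^2=0$ with respect to $g$.
\end{proof}

\section{Ideal triangles}\label{triangles}

Let $\HH^3=\{(x,y,h):h>0\}$ carry the metric $g_0=(dx^2+dy^2+dh^2)/h^2$, and put
\[
u=\log\frac{y^2+h^2}{h},\qquad q=\frac{y}{y^2+h^2}.
\]
The map $(y,h)\mapsto(q,e^{-u})$ is the inversion in the unit circle. So $(x,q,u)$ are global coordinates, and
\begin{equation}\label{metric}
g_0=du^2+(e^{-u}+q^2e^u)^2\,dx^2+e^{2u}\,dq^2 .
\end{equation}
In particular $|\nabla u|=1$, and the gradient lines of $u$ are the curves on which $x$ and $q$ are constant. The dilation $D_\lambda(x,y,h)=(\lambda x,\lambda y,\lambda h)$ acts by
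\begin{equation}\label{dilation}
(x,q,u)\longmapsto(\lambda x,\ q/\lambda,\ u+\log\lambda).
\end{equation}

We use two {\em models}. Each consists of an ideal triangle, a distinguished vertex, and coordinates $(a,b,w)$ on $\HH^3$:
\begin{center}
\begin{tabular}{cccc}
model & distinguished vertex & other vertices & $(a,b,w)$\\[1mm]
I & $\infty$ & $(\pm1,0,0)$ & $(x,\ q,\ u-\log2)$\\
II & $(0,0,0)$ & $(0,\pm1,0)$ & $(q,\ x,\ -u-\log2)$
\end{tabular}
\end{center}
The centers of the two triangles lie on the axis $x=y=0$, at heights $\sqrt3$ and $1/\sqrt3$. The {\em midpoint} of a side is its point nearest to the center; it has distance $\frac12\log3$ from the center.

\begin{lem}\label{models}
Both models have the following properties.
\begin{enumerate}
\item[\rm(a)] The two sides ending at the distinguished vertex are the gradient lines $(a,b)=(\pm1,0)$ of $w$. On them $w$ is the signed distance from the midpoint, increasing towards that vertex. On the third side $w<0$.
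\item[\rm(b)] Along these two sides $|\partial_a|$ is proportional to $e^{-w}$. In the parallel normal frame whose first vector is tangent to the plane of the triangle, $\Hess w$ equals $\diag(-1,1)$ in model~{\rm I} and $\diag(-1,\tanh(w+\log2))$ in model~{\rm II}.
\item[\rm(c)] Each covariant derivative of $w$ of positive order is bounded on the $1$-neighborhood of the part $w\ge0$ of these two sides.
\item[\rm(d)] A point on a side at distance $t$ from its midpoint has distance at least $e^{-t}/2$ from the other two sides.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is read off from the definitions; for model II use the half-plane with coordinates $(q,e^{-u})$. For a metric $du^2+A^2dx^2+B^2dq^2$ the fields $\partial_x/A$ and $\partial_q/B$ are parallel along the $u$-lines and diagonalize $\Hess u$, with eigenvalues $A_u/A$ and $B_u/B$. So (b) follows from \eqref{metric}. The set in (c) stays at bounded distance from the axis $x=y=0$, and the dilations preserve $du$ and are transitive on this axis. For (d), note that in model I the point $(1,0,2e^t)$ has distance $\operatorname{arsinh}(e^{-t})$ from the side $x=-1$, $y=0$, and use the symmetries of the triangle.
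\end{proof}

A {\em junction} is an ideal triangle in $\HH^3$ with vertices $\xi_1,\xi_2,\xi_3$ together with three isometries of $\HH^3$. The $i$-th isometry must map the triangle onto one of the two model triangles and $\xi_i$ to the distinguished vertex. Pulling back gives three coordinate systems $(a_i,b_i,w_i)$. Up to isometry there are only finitely many junctions.

Given $T>0$, put $\Sigma_i=\{w_i=T+2\}$ and label the points of this surface by $(a_i,b_i)$. The next proposition is the main step of the construction.

\begin{prp}\label{passage}
For every sufficiently large $T$ there is $s_0>0$ such that every junction admits a smooth positive function $\varphi$ on $\HH^3$ with the following properties.
\begin{enumerate}
\item[\rm(a)] We have $\|\varphi-1\|_{C^2}\le C/T$ and $\|\varphi-1\|_{C^3}\le Ce^T$. The support of $\varphi-1$ lies within distance $T+1$ of the center, and $w_1,w_2,w_3\le T+1$ on it.
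\item[\rm(b)] For $i\ne j$ there are continuous functions $A,A':[-s_0,s_0]^2\to[-2,2]$ such that, for all $s,s'\in[-s_0,s_0]$, the points
\[
\big(A(s,s'),s\big)\in\Sigma_i\qquad\text{and}\qquad\big(A'(s,s'),s'\big)\in\Sigma_j
\]
are joined by a geodesic segment of $\varphi g_0$ of length exactly $2T+4$, with initial velocity $-\nabla w_i$ and final velocity $\nabla w_j$.
\item[\rm(c)] These segments stay within hyperbolic distance $T+4$ of the center. Their midpoints are within $\varphi g_0$-distance $1$ of the center.
\end{enumerate}
\end{prp}

We call the segments in (b) {\em passages}.

\begin{proof}
{\em Step 1: interpolation along one side.} Let $(t,z)\in\RR\times\RR^2$ be Fermi coordinates along the side from $\xi_i$ to $\xi_j$, with $t=0$ at the midpoint and with the frame of Lemma~\ref{models}(b). Put $f^-=-w_i$ and $f^+=w_j$. By Lemma~\ref{models}, for $\pm t\ge0$,
\[
f^\pm=t+\tfrac12\langle W^\pm(t)z,z\rangle+O(|z|^3),\qquad W^\pm(t)=\pm\diag(-1,1)+O(e^{-2|t|}),
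\]
and $(W^\pm)'=O(e^{-2|t|})$. Let $V(t)$ be the conjugate of $\diag(1,-1)$ by the rotation through the angle $\pi(t+T)/(4T)$. Then
\[
V^2=I,\qquad V'=O(1/T),\qquad V(\pm T)=\pm\diag(-1,1).
\]
Fix a smooth function $\psi:\RR\to[0,1]$ which equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. With $\psi^\pm(t)=\psi(\pm t-T)$, define
\[
f=\psi^-f^-+\psi^+f^++(1-\psi^--\psi^+)\big(t+\tfrac12\langle V(t)z,z\rangle\big).
\]
Then $f=f^\pm$ for $\pm t\ge T$. By Lemma~\ref{models}(c), each derivative of $f$ of positive order is bounded on $|z|\le1$, uniformly in $T$. Moreover
\[
f=t+\tfrac12\langle W(t)z,z\rangle+O(|z|^3),
\]
where $W=V+O(1/T)$ and $W'=O(1/T)$ on $[-T,T]$.

Consider the error $E=|df|_{g_0}^2-1$, which vanishes for $|t|\ge T$. In Fermi coordinates $g_0=\cosh^2|z|\,dt^2+g_1$, where $g_1$ is the metric of the hyperbolic plane in normal coordinates. Hence
\[
E=\big\langle(W'+W^2-I)z,z\big\rangle+O(|z|^3),\qquad W'+W^2-I=O(1/T).
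\]
So on $z=0$ the function $E$ and its first derivatives vanish, and its second derivatives are $O(1/T)$. Its third derivatives are uniformly bounded. Put $\rho=e^{-T}/10$. On $|z|\le\rho$ we obtain
\begin{equation}\label{error}
|D^kE|\le C\rho^{2-k}/T\quad(k=0,1,2),\qquad|D^3E|\le C.
\end{equation}

{\em Step 2: the conformal factor.} Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Define
\[
\varphi=1+\sum_{\text{three sides}}\chi(|z|/\rho)\,E .
\]
Each summand is supported in the set $|t|\le T$, $|z|\le\rho$ of its side. By Lemma~\ref{models}(d) these three sets are disjoint, and each of them misses the other two sides. The bounds in (a) follow from \eqref{error}. The statement about the support follows from Lemma~\ref{models}(a), because the $w_i$ are $1$-Lipschitz. By Lemma~\ref{conformal}(a), the metric $g=\varphi g_0$ has negative curvature for large $T$.

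{\em Step 3: the passages.} Fix a side again. In a neighborhood of it we have $\varphi=|df|^2_{g_0}$. By Lemma~\ref{conformal}(b) the $g$-gradient lines of $f$ in this neighborhood are geodesics, and the side itself is one of them. Near the side, the level surfaces $f=-T-2$ and $f=T+2$ coincide with $\Sigma_i$ and $\Sigma_j$, and $\varphi=1$ there. So flowing for time $2T+4$ defines a local diffeomorphism $(a,b)\mapsto(a',b')$ from $\Sigma_i$ to $\Sigma_j$. It is defined near the point where the side meets $\Sigma_i$. That point and its image both have coordinates of the form $(\pm1,0)$.

We claim that $\partial b'/\partial a\ne0$ at this point. Varying $a$ produces a nowhere vanishing Jacobi field $J$ along the side. Near $\Sigma_i$ it equals $\partial_{a_i}$, so $|J|$ is proportional to $e^{-w_i}=e^t$ and is strictly increasing. If $\partial b'/\partial a=0$, then near $\Sigma_j$ the field $J$ is a constant multiple of $\partial_{a_j}$. So there $|J|$ is proportional to $e^{-w_j}=e^{-t}$ and is strictly decreasing. This is impossible, because $|J|$ is convex in negative curvature.

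By the implicit function theorem, for small $s,s'$ the equations $b=s$, $b'=s'$ determine $a=A(s,s')$ and $a'=A'(s,s')$ near $\pm1$. This proves (b) for small $s_0$. As $s_0\to0$ the passages converge to the segment $|t|\le T+2$ of the side, which gives (c). Since there are finitely many junctions, one $s_0$ serves for all of them.
\end{proof}

\section{The gluing construction}\label{gluing}

In this section we prove Theorem~\ref{A}. Fix a large $T$, let $s_0$ be as in Proposition~\ref{passage}, and put
\[
L_0=\max\{2T+10,\ \log(1/s_0)\}.
\]
Let $\GG$ be a finite connected trivalent graph with edge lengths $\ell(e)\ge L_0$. Loops and multiple edges are allowed. Orient the edges arbitrarily and set $\lambda_e=4e^{\ell(e)}$.

For each vertex $v$ take a copy of $\HH^3$ with a junction, whose three ideal vertices correspond to the three half-edges at $v$. Use model I for the initial half of an edge and model II for the terminal half. Denote the center by $o_v$ and the function from Proposition~\ref{passage} by $\varphi_v$.

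Let $e$ be an edge from $v$ to $v'$. Identify the copies of $\HH^3$ belonging to $v$ and $v'$ with the models assigned to the two halves of $e$, and map the first model to the second by $D_{1/\lambda_e}$. By \eqref{dilation}, the coordinates $(a,b,w)$ at $v$ and $(a',b',w')$ at $v'$ are then related by
\begin{equation}\label{transition}
b'=a/\lambda_e,\qquad b=a'/\lambda_e,\qquad w+w'=\ell(e).
\end{equation}
These relations are symmetric in the two ends of $e$. In the first model, $o_v$ and $o_{v'}$ lie on the axis $x=y=0$ at heights $\sqrt3$ and $\lambda_e/\sqrt3$. Their distance therefore exceeds $L_0$. Let $F_e$ be the plane bisecting the segment between them.

At each vertex $v$ we now have three such planes. They are orthogonal to the rays from $o_v$ to the three ideal vertices, at distance more than $L_0/2$ from $o_v$. So they are at positive distance from each other and bound a convex region $P_v$ containing the ball of radius $T+5$ about $o_v$. Gluing the regions $P_v$ along the planes $F_e$ gives a complete hyperbolic $3$-manifold $(M,g_0)$. Since the regions and their faces are contractible, $\pi_1(M)=\pi_1(\GG)=\Gamma$.

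The functions $\varphi_v$ equal $1$ near the faces, so together they define a smooth function $\varphi$ on $M$. The metric $g=\varphi g_0$ is complete and has negative curvature.

\begin{prp}\label{closed}
Let $e_1\cdots e_m$ be a closed edge path in $\GG$ which does not backtrack, also when read cyclically. Then its free homotopy class contains a closed geodesic of $(M,g)$ of length $\ell(e_1)+\cdots+\ell(e_m)$. This geodesic contains one passage at each vertex of the path, and the arc between the midpoints of the passages before and after $e_k$ has length $\ell(e_k)$.
\end{prp}

\begin{proof}
Take indices modulo $m$. At the vertex $v_k$ between $e_{k-1}$ and $e_k$, the path enters and leaves through two different half-edges. Let $A_k,A_k'$ be the functions which Proposition~\ref{passage}(b) assigns to this ordered pair. We look for parameters $s_k,s_k'\in[-s_0,s_0]$ with
\begin{equation}\label{fixed}
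s_{k+1}=\frac{A_k'(s_k,s_k')}{\lambda_{e_k}},\qquad s_k'=\frac{A_{k+1}(s_{k+1},s_{k+1}')}{\lambda_{e_k}}\qquad\text{for all }k .
\end{equation}
Since $2/\lambda_{e_k}\le s_0$, the right hand sides define a continuous map of the cube $[-s_0,s_0]^{2m}$ into itself. Brouwer's fixed point theorem gives a solution.

Consider the passages with these parameters. Let $w$ and $w'$ be the coordinate functions of the half-edges through which $e_k$ leaves $v_k$ and enters $v_{k+1}$. Comparing \eqref{fixed} with \eqref{transition}, we see that the end of the passage at $v_k$ and the start of the passage at $v_{k+1}$ lie on one gradient line of $w$. The first point has $w=T+2$ and the second has $w=\ell(e_k)-T-2$. So they are joined by a hyperbolic geodesic segment of length $\ell(e_k)-2T-4$, tangent to $\nabla w=-\nabla w'$.

Developed into $\HH^3$, the union of $P_{v_k}$ and $P_{v_{k+1}}$ along $F_{e_k}$ is convex. Hence the segment stays in this union and crosses $F_{e_k}$ once. On it $w,w'\ge T+2$, so $\varphi=1$ near it by Proposition~\ref{passage}(a). It is therefore a $g$-geodesic, and its velocity matches that of the passages at both ends.

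The passages and the connecting segments thus form a smooth closed geodesic. It crosses the faces $F_{e_1},\dots,F_{e_m}$ in this order, so it lies in the required free homotopy class. Each passage has length $2T+4$, which gives the statements about lengths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
First let $n=3$, and let $X$ be the universal cover of $(M,g)$. Every non-trivial conjugacy class of $\Gamma$ is represented by a path as in Proposition~\ref{closed}. In negative curvature the length of a closed geodesic is the translation length of its class. So the translation lengths in $X$ and $\TT$ agree.

Let $v$ be a vertex of $\TT$ and $o\in X$ the corresponding center. The pairs of fixed points of elements of $\Gamma$ are dense in $\partial\TT\times\partial\TT$. Hence for any $\gamma\in\Gamma$ the segment from $v$ to $\gamma v$ lies on the axis of some element of $\Gamma$. By Propositions~\ref{closed} and~\ref{passage}(c), the axis of that element in $X$ contains two points at distance $d_\TT(v,\gamma v)$ which are within distance $1$ of $o$ and $\gamma o$ respectively. This gives $|d(o,\gamma o)-d_\TT(v,\gamma v)|\le2$. In particular the orbit map is a quasi-isometric embedding, so $\Gamma$ is convex cocompact.

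For $n>3$, embed $\HH^3$ in $\HH^n$ and extend the action of $\Gamma$ trivially in the normal directions. Let $\pi:\HH^n\to\HH^3$ be the nearest point projection, and lift $\varphi$ to $\HH^3$. Use the conformal factor
\[
\Phi(p)=1+\chi\big(d(p,\HH^3)\big)\big(\varphi(\pi(p))-1\big).
\]
It satisfies the same $C^2$ and $C^3$ bounds as $\varphi$, up to constants, and $\Phi-1$ has compact support modulo $\Gamma$. The reflection in $\HH^3$ preserves $\Phi$. So $\HH^3$ is totally geodesic for the new metric, and distances in it and translation lengths are those of the case $n=3$.

In all dimensions Lemma~\ref{conformal}(a) gives $|K+1|\le C/T$ and $|\nabla R|\le Ce^T$. It remains to take for $T$ a large constant multiple of $1/\eps$.
\end{proof}

\section{Properties of the examples}\label{properties}

Fix $L\ge\max\{L_0,10\}$, with $L_0$ from Theorem~\ref{A}.

\begin{proof}[Proof of Theorem~\ref{B}]
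Apply Theorem~\ref{A} to a trivalent graph of rank $k$ with all edges of length $L$. All translation lengths lie in $L\ZZ$. By Dal'bo's criterion (\cite{Da00}) the geodesic flow is not topologically mixing on the non-wandering set. The Bowen-Margulis measure is finite and has this set as its support, so it is not mixing either.

Let $N(t)$ be the number of $\gamma\in\Gamma$ with $d(o,\gamma o)\le t$. Comparison with the trivalent tree shows that $N(t)$ lies between two positive multiples of $2^{t/L}$, so $\delta(\Gamma)=(\log2)/L$. Every distance $d(o,\gamma o)$ is within $2$ of $L\ZZ$. Hence $N$ is constant on each interval $(jL+2,\ jL+L-2)$, on which $e^{-\delta(\Gamma)t}$ decreases by the fixed factor $2^{1-4/L}>1$. So $e^{-\delta(\Gamma)t}N(t)$ has no limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Choose a finite connected trivalent graph with distinct edges $e_1,\dots,e_r$. Let $\ell_i$ assign the length $2L$ to $e_i$ and $L$ to every other edge. The functions $\ell_1,\dots,\ell_r$ are linearly independent. Let $X_i$ be the $3$-manifold which Theorem~\ref{A} provides for $\ell_i$, and let $l_i$ be translation length in $X_i$. All translation vectors lie in $L\ZZ^r$.

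Let $e$ be an edge of the universal covering tree. Choose $\gamma_1$ whose axis contains the two other edges at one endpoint of $e$, and $\gamma_2$ whose axis contains the two other edges at the second endpoint. Then $e$ is the bridge between the two axes, so
\[
l_i(\gamma_1\gamma_2)-l_i(\gamma_1)-l_i(\gamma_2)=2\ell_i(e)\qquad\text{for all }i .
\]
A linear relation among the $l_i$ would therefore give one among the $\ell_i$. So the translation vectors span $\RR^r$ and generate a lattice.

Finally, the first coordinate of every vector $H(o,\gamma o)$ is within $2$ of $L\ZZ$. If $t\theta_1\in L/2+L\ZZ$, all these vectors have distance at least $3$ from $t\theta$.
\end{proof}

\section{A criterion for non-arithmeticity}\label{criterion}

In this section $X$ is a Hadamard manifold with $|K+1|\le\eps\le\frac1{10}$ and $|\nabla R|\le B$, where $B\ge1$. With $\kappa_\pm=1\pm\eps$ we have $-\kappa_+^2\le K\le-\kappa_-^2$, and
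\[
2\kappa_--\kappa_+\ge\tfrac12,\qquad3\kappa_->2\kappa_+ .
\]
We begin with a quantitative form of the regularity theorem of M.~Hirsch and C.~Pugh (\cite{HP}).

\begin{lem}\label{lipschitz}
Let $v(s)$, $0\le s\le1$, be a smooth path of unit vectors of length $d$ in the Sasaki metric. After parallel transport along the path of foot points, $|\Hs(v(1))-\Hs(v(0))|\le CBd$.
\end{lem}

\begin{proof}
Choose an orthonormal frame along the path whose first vector is $v(s)$ and whose covariant derivative is $O(|v'(s)|)$. Transport it in parallel along the geodesic $\sigma_s$ with $\sigma_s'(0)=v(s)$. The variation field $J=\partial_s\sigma_s(t)$ is $O(e^{\kappa_+|t|}|v'(s)|)$. The same bound holds for $\nabla_sY$, for each frame field $Y$, because $\nabla_t\nabla_sY=R(\sigma_s',J)Y$. Hence the matrices of $R_{\sigma_s}$ in these frames satisfy
\[
|R_{\sigma_1}(t)-R_{\sigma_0}(t)|\le CBd\,e^{\kappa_+|t|}.
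\]
Let $U_0,U_1$ be the corresponding solutions of the first equation in \eqref{riccati}. Their difference $D=U_1-U_0$ is bounded and solves
\[
D'=-U_1D-DU_0-(R_{\sigma_1}-R_{\sigma_0}).
\]
As $U_0,U_1\ge\kappa_-$, we get $|D(0)|\le CBd\int_{-\infty}^0e^{(2\kappa_--\kappa_+)t}\,dt$. The chosen frame differs from a parallel one by $O(d)$, and the claim follows.
\end{proof}

Now let $\sigma$ be a geodesic from $\xi$ to $\eta$, and let $U,S$ be as in \eqref{riccati}. Consider normal vector fields $P,Q$ along $\sigma$ solving
\begin{equation}\label{linear}
P'=-UP,\qquad Q'=SQ .
\end{equation}
By \eqref{riccati}, the operator $G=U+S$ satisfies $G'=SG-GU$. It follows that
\[
\omega(P,Q)=\big\langle G(t)^{-1}Q(t),P(t)\big\rangle
\]
does not depend on $t$.

Let $\zeta\in\partial X\setminus\{\xi,\eta\}$ and write
\[
\nabla\beta_\zeta(\sigma(t))=-\cos\alpha(t)\,\sigma'(t)+N(t),\qquad N(t)\perp\sigma'(t),\quad0<\alpha(t)<\pi .
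\]
Differentiation gives $\kappa_-\sin\alpha\le\alpha'\le\kappa_+\sin\alpha$. So we can parametrize $\sigma$ such that $\alpha(0)=\pi/2$, and then
\begin{equation}\label{decay}
\frac1{\cosh(\kappa_+t)}\le|N(t)|\le\frac1{\cosh(\kappa_-t)} .
\end{equation}
The next lemma shows that the ideal triangle $\xi,\eta,\zeta$ cannot carry the twist by a right angle constructed in Section~\ref{triangles}, unless $B$ is very large.

\begin{lem}\label{twist}
There are solutions $P,Q$ of \eqref{linear} such that for $t\ge0$
\[
|P(t)-N(t)|+|Q(-t)-N(-t)|\le CBe^{-2\kappa_-t}.
\]
For every $\tau\in[0,1/\eps]$, both $P(0)$ and $Q(0)$ equal $2N(0)+O(\eps\tau+Be^{-\tau/2})$.
\end{lem}

\begin{proof}
We treat $Q$; the statement for $P$ follows by reversing $\sigma$. We work in a parallel frame. Let $\Hs_\zeta$ be the Hessian of $\beta_\zeta$ at $\sigma(t)$. Then $N'$ is the normal component of $\Hs_\zeta\sigma'$.

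From $\Hs_\zeta\nabla\beta_\zeta=0$ we get $\cos\alpha\cdot\Hs_\zeta\sigma'=\Hs_\zeta N$. For $t\le0$, Lemma~\ref{lipschitz} gives $\Hs_\zeta=\Hs(-\sigma')+O(B|N|)$. Hence
\[
N'=SN+O(B|N|^2)\qquad(t\le0);
\]
on $[-1,0]$ this is trivial by \eqref{decay}. Let $\Psi(t,s)$ be the propagator of the equation $Q'=SQ$. For $s\le t\le0$ we have $|\Psi(t,s)|\le e^{\kappa_+(t-s)}$, and therefore
\[
\partial_s\big(\Psi(t,s)N(s)\big)=O\big(Be^{\kappa_+(t-s)}e^{2\kappa_-s}\big).
\]
So $Q(t)=\lim_{s\to-\infty}\Psi(t,s)N(s)$ exists, solves \eqref{linear}, and satisfies
\begin{equation}\label{tail}
|Q(t)-\Psi(t,s)N(s)|\le CBe^{\kappa_+t}e^{(2\kappa_--\kappa_+)s}.
\end{equation}
Taking $s=t$ gives the first assertion.

Let $\Pi$ be the orthogonal projection onto $(\nabla\beta_\zeta)^\perp$. The vector $\Pi\sigma'$ has norm $|N|$ and normal component $\cos\alpha\cdot N$. Since $\Hs_\zeta$ is within $\eps$ of the identity on the image of $\Pi$, we get $N'=\cos\alpha\cdot N+O(\eps|N|)$. Thus the unit vector $N/|N|$ has derivative $O(\eps)$. Together with \eqref{decay} this yields, for $\eps\tau\le1$,
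\[
e^\tau N(-\tau)=2N(0)+O(\eps\tau+e^{-\tau}).
\]
Also $e^{-\tau}\Psi(0,-\tau)=I+O(\eps\tau)$, because $|S-I|\le\eps$. Now apply \eqref{tail} with $t=0$ and $s=-\tau$.
\end{proof}

Suppose next that $\sigma$ is the axis of a hyperbolic isometry $\gamma$ with translation length $l$ and attracting fixed point $\eta$. It acts on vector fields along $\sigma$ by $(\gamma_*Q)(t)=d\gamma\,Q(t-l)$. This action preserves the two solution spaces of \eqref{linear} and the pairing $\omega$.

\begin{lem}\label{expansion}
With $P,Q$ from Lemma~\ref{twist}, as $k\to\infty$,
\[
[\xi,\gamma^{-k}\zeta;\eta,\gamma^k\zeta]=-\omega(P,\gamma_*^{2k}Q)+O(e^{-3\kappa_-kl}).
\]
Here the implied constant may depend on $X$, $\gamma$ and $\zeta$.
\end{lem}

\begin{proof}
Put $\rho=e^{-\kappa_-kl}$ and $p=\sigma(0)$, and normalize all Busemann functions to vanish at $p$. The normal components of the gradients of $\beta_{\gamma^{-k}\zeta}$ and $\beta_{\gamma^k\zeta}$ at $p$ are
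\[
P_k=d\gamma^{-k}N(kl),\qquad Q_k=d\gamma^kN(-kl).
\]
By \eqref{decay} both are $O(\rho)$, and the gradients themselves are within $O(\rho)$ of $\sigma'(0)$ and $-\sigma'(0)$. By Lemma~\ref{twist},
\begin{equation}\label{PkQk}
P_k=(\gamma_*^{-k}P)(0)+O(\rho^2),\qquad Q_k=(\gamma_*^kQ)(0)+O(\rho^2).
\end{equation}

Let $\xi'\in\{\xi,\gamma^{-k}\zeta\}$ and $\eta'\in\{\eta,\gamma^k\zeta\}$. For $z\perp\sigma'(0)$ put $F(z)=(\beta_{\xi'}+\beta_{\eta'})(\exp_pz)$. The gradient $Z$ of $F$ at $0$ is $0$, $P_k$, $Q_k$ or $P_k+Q_k$, according to the four choices. Taylor's formula along the rays from $p$ and Lemma~\ref{lipschitz} give, for $|z|\le1$,
\[
F(z)=\langle Z,z\rangle+\tfrac12\langle G(0)z,z\rangle+O(\rho|z|^2+|z|^3).
\]
As $k\to\infty$ the geodesic from $\xi'$ to $\eta'$ converges to $\sigma$. So for large $k$ it passes through a point $\exp_pz_0$ with $z_0\perp\sigma'(0)$ small, and $m(\xi',\eta')=F(z_0)=\min F$. From $F(z_0)\le F(0)=0$ we get $z_0=O(\rho)$. Therefore
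\[
m(\xi',\eta')=-\tfrac12\langle G(0)^{-1}Z,Z\rangle+O(\rho^3).
\]
The alternating sum of these four numbers is $-\langle G(0)^{-1}Q_k,P_k\rangle+O(\rho^3)$. The claim follows from \eqref{PkQk} and the invariance of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $c\le\frac14$ be small, $\eps\le c^2$ and $B=e^{c/\eps}$. Choose a hyperbolic element $\gamma\in\Gamma$ with axis $\sigma$, and a limit point $\zeta$ not fixed by $\gamma$. Apply Lemma~\ref{twist} with $\tau=4c/\eps$. Then $\eps\tau=4c$ and $Be^{-\tau/2}=e^{-c/\eps}\le c$. Since $|N(0)|=1$ and $G(0)=2I+O(\eps)$, we obtain
\[
\omega(P,Q)=2+O(c).
\]
So $\omega(P,Q)\ne0$ if $c$ is small enough in terms of $n$.

Assume that the length spectrum of $\Gamma$ is arithmetic. The cross ratios in Lemma~\ref{expansion} tend to $0$, so by Lemma~\ref{cross} they vanish for all large $k$. Hence
\[
x_k:=\omega(P,\gamma_*^{2k}Q)=O(e^{-3\kappa_-kl}).
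\]
On the solution space of $Q'=SQ$, with the norm $|Q(0)|$, the operator $\gamma_*^{-1}$ has norm at most $e^{\kappa_+l}$. So $\sum_{k\ge0}x_kz^k$ is a rational function which vanishes at infinity and has all its poles in $|z|\le e^{2\kappa_+l}$. By the bound on $x_k$ it is holomorphic in the larger disc $|z|<e^{3\kappa_-l}$. It therefore vanishes identically. In particular $\omega(P,Q)=x_0=0$, a contradiction.
\end{proof}

\end{document}
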